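\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Rad{\operatorname{Rad}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\ara{\operatorname{ara}}
\newcommand\cd{\operatorname{cd}}
\newcommand\height{\operatorname{height}}
\newcommand\CH{\operatorname{CH}}
\newcommand\SL{\operatorname{SL}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Set-theoretic complete intersections]
{On set-theoretic complete intersections and localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathfrak p$ be a prime ideal of height at least three in a
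polynomial ring over an infinite field of positive characteristic. We
prove that $\mathfrak p$ is a set-theoretic complete intersection as
soon as it is so locally. There is no restriction on its dimension or
on its singularities. More generally, on a smooth affine variety an
effective cycle of codimension $r\geq 3$ has a multiple cut out by $r$
equations if and only if this holds locally and the cycle is torsion
in the Chow group. In particular, local complete intersections of
codimension at least three in affine space are set-theoretic complete
intersections. The proof rests on a classification of the systems of
equations with a given zero set by a class in $K_1$ of its complement.
\end{abstract}

\maketitle

\section{Introduction}

For a proper ideal $\mathfrak a$ of a Noetherian ring $A$ let
$\ara\mathfrak a$ be the least number of elements that generate
$\mathfrak a$ up to radical, and let $\cd(\mathfrak a,A)$ be its
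cohomological dimension. Then
\[
\height\mathfrak a\leq\cd(\mathfrak a,A)\leq\ara\mathfrak a ,
\]
and $\mathfrak a$ is a set-theoretic complete intersection when the
outer terms agree. The standard obstructions to this property are
local. Over a Gorenstein local ring the middle term is equivalent to
the formal grade studied by Schenzel \cite{Sch}, which in turn controls
the connectedness of $V(\mathfrak a)$. This leaves the question whether
a polynomial ring has any global obstruction at all.

For local complete intersections this is a question of Murthy (cf.\ the
survey \cite{Ly2}). Positive answers are due to Ferrand, Szpiro and
Mohan Kumar for curves (cf.\ \cite{Sz}, \cite{MK}) and to Boraty\'nski
\cite{Bo} when the conormal module is free. For surfaces in positive
characteristic see Lyubeznik \cite{Ly1} and Das \cite{Da}. For
arbitrary singularities there is the theorem of Cowsik and Nori
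\cite{CN} on affine curves in positive characteristic. We prove a
local-global principle in every dimension.

\begin{theorem}\label{1.1}
Let $A$ be a polynomial ring over an infinite field of characteristic
$p>0$, and let $\mathfrak p$ be a prime ideal of height at least $3$.
Then $\mathfrak p$ is a set-theoretic complete intersection if and only
if $\mathfrak pA_{\mathfrak m}$ is so for all maximal ideals
$\mathfrak m\supseteq\mathfrak p$.
\end{theorem}

It is a particular case of a result on cycles. Call an effective cycle
of codimension $r$ a \emph{$\Q$-complete intersection} if one of its
positive multiples is the cycle of a subscheme defined by $r$
equations.

\begin{theorem}\label{1.2}
Let $X$ be a smooth affine variety over an infinite perfect field $k$
of characteristic $p>0$. An effective cycle $Z$ of codimension
$r\geq 3$ is a $\Q$-complete intersection if and only if
\begin{itemize}
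\item[(a)] it is so in the henselization of every local ring of $X$,
and
\item[(b)] its class in $\CH^r(X)$ is torsion.
\end{itemize}
\end{theorem}

\begin{corollary}\label{1.3}
Let $A$ be as in Theorem \ref{1.1}.
\begin{itemize}
\item[(a)] A local complete intersection ideal of pure height at least
$3$ is a set-theoretic complete intersection.
\item[(b)] Suppose that the ground field is perfect. Let $\mathfrak p$
be a prime of height at least $3$ with $A/\mathfrak p$ normal. Then
$\mathfrak p$ is a set-theoretic complete intersection if and only if
$\mathfrak p\widehat{A_{\mathfrak q}}$ is so for all primes
$\mathfrak q\supseteq\mathfrak p$.
\end{itemize}
\end{corollary}

The difficulty is that two local systems of equations generate
unrelated ideals, so that there are no transition matrices to patch
with. We replace matrices by \emph{moves}. A move adds to one entry of
$F=(F_1,\ldots,F_r)$ an element of the radical of the other entries.
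Put $\psi_mF=(F_1,\ldots,F_{r-1},F_r^m)$.

\begin{theorem}\label{1.4}
Let $X$ be as in Theorem \ref{1.2}, and let $R$ be the perfect closure
of its coordinate ring. Let $F,F'$ be $r$-tuples of functions that
define the same cycle of codimension $r\geq3$. Then there are $m\geq1$
and $g\in\SL_r(R)$ such that $\psi_mF'$ arises from $g\,\psi_mF$ by
finitely many moves over $R$.
\end{theorem}

The method does not reach characteristic zero or codimension two. For a
reducible set it requires local equations whose multiplicities along
the components are proportional to those of one global cycle. We do not
know whether this requirement can be dropped.

Section 2 collects the notation and the results we quote. In Section 3
we show that a polynomial family of tuples with constant zero set is
trivial up to moves. This is the key step, and it is elementary.
Section 4 determines the space of all tuples with a given zero set when
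there is an equation to spare. Section 5 treats the borderline case and
contains the proofs of the above statements. The use of $p$-th roots
goes back to Cowsik and Nori \cite{CN}, and the patching arguments are
modelled on those of Quillen \cite{Qu} and Suslin \cite{Su2}. For
unimodular rows we rely on Suslin \cite{Su1} and on Asok, Fasel and
Hopkins \cite{AFH}.

\section{Preliminary Results}

\subsection{Notation}
Fix an infinite perfect field $k$ of characteristic $p>0$ and an
integer $r\geq3$. The letter $q$ stands for a power of $p$. Unless
otherwise stated, $R$ is the perfect closure of an arbitrary finitely
generated $k$-algebra and $X=\Spec R$. Polynomial rings and products
are tacitly replaced by their perfect closures, and closed subsets
carry the reduced structure. We write $X_s=\Spec R_s$.

In $R$ we may use non-negative exponents from $\mathbb Z[1/p]$, and
\begin{equation}\label{rad}
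\Rad(x_1,\ldots,x_m)=\bigcup_q\,(x_1^{1/q},\ldots,x_m^{1/q}).
\end{equation}
Hence a sum of radical ideals is radical. So functions on two closed
subsets that agree on the intersection have a common extension to $X$.

We identify $\Rad(s)$ with its isomorphic image in $R_s$. If
$x\in\Rad(s)$, then $xs^{-\varepsilon}\in\Rad(s)$ for all small
$\varepsilon>0$. Therefore, if $P\in R[\sigma]$ is constant modulo
$\Rad(s)$ and $\varepsilon$ is small, then $P(\chi)$ is a well-defined
element of $P(0)+\Rad(s)$ for every $\chi\in s^{-\varepsilon}R$.

\subsection{Moves and homotopies}
A \emph{tuple} is a column $F\in R^r$. Its zero set is denoted by
$V(F)$.

\begin{definition}\label{2.1}
Write $F\sim F'$ if $F$ and $F'$ are joined by a chain of moves. Write
$F\approx F'$ if $\psi_mF\sim\psi_mF'$ for some $m\geq1$. A
\emph{homotopy} is a tuple $F(\sigma)\in R[\sigma]^r$ with zero set
$V(F(0))\times\A^1$.
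\end{definition}

\begin{lemma}\label{2.2}
\begin{itemize}
\item[(a)] A move is realized by a homotopy. The relation $\sim$ is
preserved by ring homomorphisms and by raising a fixed entry to a
power. Moreover $gF\sim F$ for $g$ in the elementary group $E_r(R)$.
\item[(b)] A chain of moves starting at the restriction of $F$ to a
closed subset lifts to a chain of moves starting at $F$.
\item[(c)] For any two entries $x,y$ of a tuple and any unit $\lambda$
we have $(x^m,y)\sim(x,y^m)$ and $(\lambda^{p-1}x,y)\sim(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear, and (b) follows from \eqref{rad}. Elementary
matrices give $(x,y)\sim(y,-x)$. Whence
$(x^m,y)\sim(y^m,-x)\sim(x,y^m)$. They also give
$(\lambda x^{1/p},y)\sim(x^{1/p},\lambda y)$. Whence
$(\lambda^px,y)\sim(x,\lambda y)\sim(\lambda x,y)$.
\end{proof}

We use two classical facts about $E_r$ for $r\geq3$.
\begin{itemize}
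\item[(E1)] If $A$ is smooth over $k$ and $F\in A[\sigma]^r$ is
unimodular, then $F=\gamma F(0)$ with $\gamma\in E_r(A[\sigma])$. This
follows from the theorems of Lindel \cite{Li} and Vorst \cite{Vo}. It
passes to perfect closures.
\item[(E2)] Let $\alpha$ be a row and $w$ a column over a commutative
ring. If $\alpha w=0$ and some entry of $w$ is zero, then
$1+w\alpha\in E_r$ (cf.\ \cite[\S1]{Su2}).
\end{itemize}

\subsection{The class of a tuple}
For a $k$-scheme $U$ let $T(U)$ be the infinite loop space with
\[
\pi_nT(U)=KH_{n+1}(U)^{(r)}_{\Q},
\]
given by the weight $r$ summand of rational homotopy $K$-theory (cf.\
\cite{We}, \cite{Ri}, \cite{Ci}). The functor $T$ is homotopy invariant
and unchanged by perfection. It satisfies Mayer--Vietoris for open
covers and for finite closed covers. For affine $U$ we have
$KH_*(U)_{\Q}=K_*(U)_{\Q}$, because $p>0$. For smooth $U$ we have
$\pi_nT(U)=H^{2r-1-n}(U,\Q(r))$.

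In the rest of this subsection the schemes are not perfected. Put
$S=\A^r\setminus0$ and $\nu=(r-1)!$. The quadric $Q$ with equation
$\sum x_iy_i=1$ is an affine bundle over $S$. By Suslin's theorem
\cite{Su1} there is a morphism $\beta:Q\to\SL_r$ with last column
$\psi_\nu x$. We may assume $\beta(e_r,e_r)=1$. Its class in
$K_1(Q)_{\Q}$ is a generator $\theta$ of
$\pi_0T(Q)=\pi_0T(S)\simeq\Q$. Fix a point of $T(S)$ representing
$\theta$. By pull-back, a tuple $F$ without zeros on $U$ gives a point
$\theta(F)\in T(U)$, and a homotopy gives a path. On $\pi_0$ there are
the formulas
\begin{equation}\label{theta}
\theta(\psi_mF)=m\,\theta(F),\qquad
\theta(gF)=\theta(ge_r)+\theta(F)\quad(g\in\SL_r).
\end{equation}
It is enough to check them on $S$ and on $\SL_r\times S$. There they
follow from the decomposition
$\pi_0T(U\times S)=\pi_0T(U)\oplus\Q\theta$ for smooth connected $U$,
in which the second component is measured by the residue along
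$U\times0$.

The next statement is in essence contained in \cite{AFH}.

\begin{lemma}\label{2.3}
Let $U$ be a smooth affine $k$-scheme. Every element of $\pi_0T(U)$ has
a positive multiple of the form $\theta(F)$ with $F:U\to S$. If
$\theta(F)=\theta(F')$, then $\psi_mF$ and $\psi_mF'$ are joined by a
chain of homotopies for some $m$.
\end{lemma}

\begin{proof}
Chains of homotopies compute the set $[U,S]$ of morphisms in the
motivic homotopy category (cf.\ \cite[\S4]{AHW2}). So it suffices to
show that $\theta$ identifies the telescope of the maps
$\psi_m:S\to S$ with $K(\Q(r),2r-1)$.

The space $S$ is $\A^1$-simply connected, and its pointed self-maps are
classified by their effect on $\pi_{r-1}^{\A^1}$, that is, by a degree
in $GW(k)$ (cf.\ \cite[Cor.~6.43]{Mo}). For even $m$ the degree of
$\psi_m$ is $m/2$ times the hyperbolic plane. The map $\beta^me_r$
induces $m\,(\psi_\nu)_*$ on all homotopy sheaves. Hence it is
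homotopic to $\psi_{m\nu}$. It follows that the homotopy sheaves of the
telescope are uniquely divisible. Finally
$\theta:S\to K(\Q(r),2r-1)$ is a rational equivalence by
\cite[Thm.~2]{AFH}, since $k$ is not formally real.
\end{proof}

\section{On homotopies of equations}

\subsection{Homotopies and moves}
We begin with a homotopy in which one entry is superfluous wherever the
others vary.

\begin{lemma}\label{3.1}
Let $a,u\in R$. Let $G\in R[\tau]^{r-1}$ be constant modulo $\Rad(a)$
and without zeros on $X_a\times\A^1$. Then $(u,G(0))\sim(u,G(1))$.
\end{lemma}

\begin{proof}
Put $b=a^\varepsilon$. For small $\varepsilon>0$ the vector $G(u/b)$ is
defined over $R$. By expanding $G$ at $0$ and at $1$ we see that
\[
G(u/b)\equiv G(0)\bmod\Rad(u),\qquad
G(u/b)\equiv G(1)\bmod\Rad(u-b).
\]
Neither $G(u/b)$ nor $G(1)$ has a zero on $X_a$, so $b$ lies in the
radical of each of them. Therefore
\[
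(u,G(0))\sim(u,G(u/b))\sim(u-b,G(u/b))\sim(u-b,G(1))\sim(u,G(1)).
\qedhere
\]
\end{proof}

\begin{theorem}\label{3.2}
Let $F(\sigma)$ be a homotopy. Then $F(0)\sim F(1)$. Moreover
$F(\sigma)\sim F(0)$ over $R[\sigma]$.
\end{theorem}

\begin{proof}
We prove the second statement, by Noetherian induction on $X$. Put
$Y=V(F(0))$. If $Y=X$, there is nothing to show. Otherwise choose
$s\in R$ such that $X_s$ is non-empty, is the perfection of a smooth
scheme, and some entry of $F(0)$ is a unit on it. Then
$Y\subseteq V(s)$. By the inductive hypothesis for $V(s)$ and
\ref{2.2}(b) we may assume that $F$ is constant modulo $\Rad(s)$. The
new tuple is joined to the old $F(0)$ by homotopies. So (E1) gives
$F=\gamma e_1$ with $\gamma\in E_r(R_s[\sigma])$.

\emph{Step 1. We may assume that the leading coefficient of $F$ with
respect to $\sigma$ is unimodular over $R_s$.} Write $\gamma$ as a
product of elementary matrices. Consecutive partial products have a
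column in common. Hence there are vectors
$F=v_0,v_1,\ldots,v_m=e_1$ over $R_s[\sigma]$ such that $v_{i-1}$ and
$v_i$ are distinct columns of an invertible matrix. Choose rows
$\alpha_i$ with $\alpha_iv_{i-1}=1$ and $\alpha_iv_i=0$. Put
$z=(s\sigma)^N$ and
\[
P=(1+zv_m\alpha_m)\cdots(1+zv_1\alpha_1).
\]
As $\alpha_i$ is unimodular, $v_i$ is a linear combination of Koszul
relations of $\alpha_i$. So $1+zv_i\alpha_i$ is a product of matrices
as in (E2). For large $N$ all denominators can be cleared, and $P$
comes from an element of $E_r(R[\sigma])$ congruent to $1$ modulo
$\Rad(s)$. Furthermore
\[
PF=z^me_1+\sum_{j<m}z^jw_j
\]
with vectors $w_j$ independent of $N$. For large $N$ its leading
coefficient is $s^{Nm}e_1$. Replace $F$ by $PF$.

\emph{Step 2.} Now $F$ defines a morphism
$X_s\times\PP^1\to\PP^{r-1}$. For a closed point $x\in X_s$ the image
of $x\times\PP^1$ misses a $k$-rational point, because $r\geq3$ and $k$
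is infinite. By properness the same point is missed over a
neighbourhood of $x$. So there are $a_1,\ldots,a_n\in sR$ and a
relation $\sum a_jb_j=1$ in $R_s$ such that the image of each
$X_{a_j}\times\PP^1$ misses a $k$-rational point. Put
\[
d_j=(a_jb_j)^{1/q}\sigma,\qquad \chi_j=d_1+\cdots+d_j .
\]
Then $\chi_0=0$ and $\chi_n=\sigma$. For large $q$ the poles of the
$d_j$ along $s$ are so small that $F(\chi_{j-1}+\tau d_j)$ is defined
over $R[\sigma,\tau]$.

Fix $j$. After applying a matrix in $\SL_r(k)=E_r(k)$ we have
$F=(u,G)$, where $G$ has no zeros on $X_{a_j}\times\A^1$. The tuple
$F(\chi_{j-1}+\tau d_j)$ is independent of $\tau$ on $V(s)$ and on
$V(a_j)\cap X_s$, hence modulo $\Rad(a_j)$. By Lemma \ref{3.1} over
$R[\sigma]$,
\[
F(\chi_{j-1})\sim(u(\chi_{j-1}),G(\chi_j)).
\]
Finally $u(\chi_j)-u(\chi_{j-1})\in\Rad(a_j)\subseteq\Rad(G(\chi_j))$.
So $F(\chi_{j-1})\sim F(\chi_j)$ for all $j$, as required.
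\end{proof}

\subsection{The space of equations}
Let $\Delta^n$ be the algebraic $n$-simplex. For a closed subset
$Y\subseteq X$ let $\cS(X,Y)$ be the simplicial set whose $n$-simplices
are the tuples on $X\times\Delta^n$ with zero set $Y\times\Delta^n$.
Let $\cS_\infty(X,Y)$ be its direct limit along
$\psi_2,\psi_3,\ldots$. By \eqref{theta} the suitably rescaled classes
define a map
\[
\theta:\cS_\infty(X,Y)\to T(X\setminus Y),
\]
compatible with pull-backs.

\begin{corollary}\label{3.3}
For a closed subset $X'\subseteq X$ the restriction
$\cS(X,Y)\to\cS(X',Y\cap X')$ is a Kan fibration. In particular
$\cS(X,Y)$ is a Kan complex, and its components are the classes for
$\sim$.
\end{corollary}

\begin{proof}
A lifting problem for a horn $\Lambda\subset\Delta^n$ is a tuple $F$ on
$W=(X\times\Lambda)\cup(X'\times\Delta^n)$. The linear contraction of
$\Delta^n$ to the apex of the horn preserves $W$. By \ref{3.2} the
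tuple $F$ is joined by moves to the pull-back of its value at the apex.
That pull-back extends to $X\times\Delta^n$ with zero set
$Y\times\Delta^n$. By \ref{2.2}(b) so does $F$.
\end{proof}

\section{Existence results}

The aim of this section is the following Oka principle.

\begin{theorem}\label{4.1}
Let $Y=V(f_1,\ldots,f_l)$ with $l<r$. Then
$\theta:\cS_\infty(X,Y)\to T(X\setminus Y)$ is a weak equivalence.
\end{theorem}

For fixed $l$ it suffices to prove the following statement for all $X$.
\begin{itemize}
\item[$(*)$] Let $X'\subseteq X$ be closed, let $F$ be a tuple on $X'$
with zero set $Y\cap X'$, and let $\eta\in\pi_0T(X\setminus Y)$
restrict to $\theta(F)$. Then some $\psi_mF$ extends to a tuple on $X$
with zero set $Y$ and class $m\eta$.
\end{itemize}
Indeed, $T(U\times\partial\Delta^{n+1})$ is the space of maps from the
$n$-sphere to $T(U)$. So $(*)$ for
$X\times\partial\Delta^{n+1}\subset X\times\Delta^{n+1}$ gives the
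injectivity on $\pi_n$. The surjectivity follows from $(*)$ for
$\emptyset\subset X$ and for
$X\times\{\text{vertex}\}\subset X\times\partial\Delta^{n+1}$.

\subsection{On unimodular rows}

\begin{lemma}\label{4.2}
The statement $(*)$, and so Theorem \ref{4.1}, holds for
$Y=\emptyset$.
\end{lemma}

\begin{proof}
By \ref{2.3} there is, for each $N$, a morphism $\rho_N:\SL_N\to S$
whose class is a positive multiple of the weight $r$ component of the
class of the universal matrix. A positive multiple of $\eta$ is the
class of a matrix $g\in\SL_N(R)$. Then $\theta(\rho_N(g))$ is a
positive multiple of $\eta$. In view of \ref{2.2}(b) it remains to show
that unimodular tuples $F,F'$ with $\theta(F)=\theta(F')$ satisfy
$F\approx F'$.

Lift them to points $\tilde F,\tilde F'$ of $Q$. For some $m$ the
matrices $\beta(\tilde F)^m$ and $\beta(\tilde F')^m$ have the same
class in $K_1$. For large $N$ they are therefore joined by a polynomial
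path in $\SL_N$. So the morphism $\mu=\rho_N\circ\beta^m:Q\to S$ takes
homotopic values at $\tilde F$ and $\tilde F'$. The class of $\mu$ is a
positive multiple of $\theta$. By \ref{2.3}, applied to $Q$, some
$\psi_a\mu$ is joined to some $\psi_bx$ by homotopies. Now \ref{3.2}
gives $\psi_bF\sim\psi_bF'$.
\end{proof}

By means of $\beta$ we obtain the following consequence.

\begin{corollary}\label{4.3}
Each element of $\pi_0T(X)$ has a positive multiple $\theta(ge_r)$ with
$g\in\SL_r(R)$. Each element of $\pi_1T(X)$ has a positive multiple
$\theta(ge_r)$ with $g\in\SL_r(R[\sigma])$ and $g(0)=g(1)=1$.
\end{corollary}

\subsection{A lifting lemma}
Let $\Gamma=V(f_1,\ldots,f_j)$ and $t\in R$. Put
$Y=\Gamma\cap V(t)$ and $K=\Gamma\setminus Y$. An \emph{arc} on $X$ is
a tuple $F(w)$ on $X\times\A^1$ with zero set
$(Y\times\A^1)\cup(\Gamma\times0)$. Arcs on closed subsets and on $X_t$
are defined by restriction of these data.

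We shall use that $X_t$ can be shrunk to lie in any given open
neighbourhood of $K$, without changing $Y$. To this end multiply $t$ by
an element that agrees with a power of $t$ on $\Gamma$ and vanishes on
the complement of the neighbourhood in $X_t$.

\begin{lemma}\label{4.4}
Suppose that Theorem \ref{4.1} holds for $l=j$. Let $X'\subseteq X$ be
closed. Let $F$ denote an arc on $X'$ and an arc on $X_t$ that agree on
$X'_t$. Suppose that the class of $F(1)$ in the homotopy fibre product
\[
T(X'\setminus Y)\times_{T(X'_t)}T(X_t)
\]
is the image of an element $\eta\in\pi_0T(X\setminus Y)$.
\begin{itemize}
\item[(a)] There is an $m$ such that for all large $N$ the arc
$\psi_mF(t^Nw)$ on $X'$ extends to an arc $H$ on $X$.
\item[(b)] Suppose that on $X_t$ we have $F(w)=F(w,0)$ for a tuple
$F(w,w')$ with zero set $K\times\{(0,0)\}$. Then $H$ can be chosen with
$\theta(H(1))=m\eta$.
\end{itemize}
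\end{lemma}

\begin{proof}
Put $U=X\setminus\Gamma$ and $U'=U\cap X'$. Choose a point representing
$\eta$ and a path from its image to $\theta(F(1))$. Over $U'$ and $U_t$
the arc $F$ is a homotopy from $F(0)$ to $F(1)$. So we get a point in
the homotopy fibre of
\[
T(U)\to T(U')\times_{T(U'_t)}T(U_t)
\]
over $\theta(F(0))$. Apply Theorem \ref{4.1} to $\Gamma$ in $X$, $X'$,
$X_t$ and $X'_t$, and use \ref{3.3}. It follows that this point is
represented, for some $m$, by
\begin{itemize}
\item[--] a tuple $G$ on $X$ with zero set $\Gamma$ that equals
$\psi_mF(0)$ on $X'$, and
\item[--] a homotopy $G_\sigma$ on $X_t$ from $\psi_mF(0)$ to $G$ that
is constant on $X'_t$.
\end{itemize}
Apply \ref{3.3} to $(X_t\times0)\cup(X'_t\times\A^1)\subseteq
X_t\times\A^1$. It provides a homotopy of arcs $H_\sigma(w)$ on $X_t$,
constant on $X'_t$, with $H_0=\psi_mF$ and $H_\sigma(0)=G_\sigma$.

Since $H_1(0)=G$, the coefficients of $H_1(t^Nw)-G$ lie in $\Rad(t)$
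for large $N$. So $H(w)=H_1(t^Nw)$ is defined on $X$ and equals $G$ on
$V(t)$. It is an arc, and it restricts to $\psi_mF(t^Nw)$ on $X'$. This
proves (a).

For (b) use the cover $X\setminus Y=U\cup X_t$. The tuple $H(1)$ is
joined to $G$ over $U$ by $H(w)$. It is joined to $\psi_mF(t^N)$ over
$X_t$ by $H_\sigma(t^N)$. Over $U_t$ the family $H_\sigma(t^Nw)$ has no
zeros. Hence $\theta(H(1))$ arises by gluing $\theta(G)$ and
$\theta(\psi_mF(t^N))$ along the path that follows $G_\sigma$ back to
$\psi_mF(0)$ and then the segment from $w=0$ to $w=t^N$. By the choice
of $G$ and $G_\sigma$, the class $m\eta$ has the same description with
$1$ in place of $t^N$. Along the polygon
\[
(1,0),\ (1,1),\ (t^N,1),\ (t^N,0)
\]
the family $F(w,w')$ joins $F(1)$ to $F(t^N)$ without zeros on $X_t$.
Over $U_t$ it has no zeros on the whole $(w,w')$-plane. So the two
gluings agree.
\end{proof}

\subsection{The proof of Theorem \ref{4.1}}
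For $l=0$ both sides are contractible. Let $1\leq l<r$ and suppose that
the theorem holds for $l-1$. Put $\Gamma=V(f_1,\ldots,f_{l-1})$ and
$t=f_l$. We prove $(*)$, and are free to replace $(F,\eta)$ by
$(\psi_mF,m\eta)$.

By \ref{4.2} and \ref{3.3} we may assume that $F|_{X'_t}$ extends to a
unimodular tuple on $X_t$, again called $F$, such that $\eta$ maps to
the class of $F$ in $T(X'\setminus Y)\times_{T(X'_t)}T(X_t)$. After
applying $\psi_\nu$ there is a basis $v_1,\ldots,v_{r-1},F$ of $R_t^r$.
We may take $v_i\in tR^r$. Each of the following objects is constructed
on $X'$ and on $X_t$, compatibly on $X'_t$.

On $\Gamma\cap X'$ the entries of $F$ lie in $\Rad(t)$. So there are
$\delta>0$ and a vector $\omega$ with $F=t^\delta\omega$ along
$\Gamma$. Choose $q$ so large that the entries of $F-t^\delta\omega$
lie in $(\varphi_1,\ldots,\varphi_{l-1})^2$, where
$\varphi_i=f_i^{1/q}$. Put
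\[
F^\sharp=F+\sum_{i<l}\varphi_iv_i .
\]
The segment from $F$ to $F^\sharp$ is a homotopy, since it has no zeros
where $t\neq0$ and is constant where $t=0$.

The vectors $v_1,\ldots,v_{r-1},\omega$ form a basis near $K$, and
$v_{r-1}$ does not occur in the above sum. By Nakayama's lemma the
coefficients of
\[
F^\sharp\wedge\omega\wedge v_{r-1}
\]
generate the ideal $(\varphi_1,\ldots,\varphi_{l-1})$ near $K$. So
their zero set in $X'$ is $(\Gamma\cap X')\cup\Gamma^*$, where
$\Gamma^*$ is closed and $\Gamma\cap\Gamma^*\subseteq Y$. Choose a
function $b$ equal to $t^\delta$ along $\Gamma$ and to $0$ on
$\Gamma^*$. Define
\[
F(w,w')=F^\sharp+b\,\bigl((w-1)\,\omega+w'v_{r-1}\bigr).
\]
Along $K$ this is $t^\delta(w\omega+w'v_{r-1})$. On $\Gamma^*$ it is
$F^\sharp$. It does not vanish where the wedge product is non-zero.
Hence its zero set over $X'$ is the restriction of
$(Y\times\A^2)\cup(\Gamma\times\{(0,0)\})$. After shrinking $X_t$
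around $K$, the same is true over $X_t$.

Now Lemma \ref{4.4} applies to the arcs $F(w,0)$. It gives a tuple
$H(1)$ on $X$ with zero set $Y$ and class $m\eta$ that restricts to
$\psi_mF(t^N,0)$ on $X'$. The polygon used in that lemma joins
$F(t^N,0)$ to $F(1,0)=F^\sharp$ by homotopies on $X'$. By \ref{3.3} the
tuple $\psi_mF$ extends to a tuple homotopic to $H(1)$. This proves
$(*)$. \qed

\section{Uniqueness and localization}

\subsection{The borderline case}
We now drop the spare equation.

\begin{lemma}\label{5.1}
Let $\Gamma=V(f_1,\ldots,f_{r-1})$ and $Y=\Gamma\cap V(t)$. Let
$F_0,F_1$ be arcs on $X$ with $\theta(F_0(1))=\theta(F_1(1))$ in
$\pi_0T(X\setminus Y)$. Suppose that $F_0\approx F_1$ over $R_t[w]$.
Then $F_0(t^Nw)\approx F_1(t^Nw)$ over $R[w]$ for all large $N$.
\end{lemma}

\begin{proof}
After applying some $\psi_m$ there is a homotopy of arcs $F_\sigma$ on
$X_t$ (cf.\ \ref{3.3}). Choose a path in $T(X\setminus Y)$ from
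$\theta(F_0(1))$ to $\theta(F_1(1))$. Its restriction to $X_t$ differs
from the path $\theta(F_\sigma(1))$ by an element
$\xi\in\pi_1T(X_t)$. By \ref{4.3} some $n\xi$ is represented by a loop
$g(\sigma)$ in $\SL_r$. Replace $F_\sigma$ by
$g(\sigma)\,\psi_nF_\sigma$. By \eqref{theta} the difference is now
zero. So \ref{4.4}(a) applies to $X\times\{0,1\}\subset X\times\A^1$.
It yields a homotopy over $R[w]$, and \ref{3.2} finishes the proof.
\end{proof}

The next lemma serves to remove the factor $t^N$.

\begin{lemma}\label{5.2}
Let $f\in R^{r-1}$. Suppose that the tuples $(f,h)$ and $(f,h')$ have
the same zero set and the same class. Then $(f,h)\approx(f,h')$.
\end{lemma}

\begin{proof}
Put $\Gamma=V(f)$ and $t=hh'$. The arcs $(f,hw)$ and $(f,h'w)$ satisfy
the hypothesis of \ref{5.1}, by \ref{2.2}(c). So there are $m,N$ with
\[
\psi_m(f,ht^Nw)\sim\psi_m(f,h't^Nw)\quad\text{over }R[w].
\]
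Both $h$ and $h'$ lie in $\Rad(f,t)$. For large $n$ each monomial
$h^ih'^j$ with $i+j=n-1$ is therefore a multiple of $t^N$ modulo $(f)$.
By specializing $w$ we obtain
\[
\psi_m(f,h^{i+1}h'^j)\sim\psi_m(f,h^ih'^{j+1}).
\]
Together these relations give $\psi_m(f,h^n)\sim\psi_m(f,h'^n)$.
\end{proof}

\begin{theorem}\label{5.3}
Let $F,F'\in R^r$ have the same zero set $Y$. Then $F\approx F'$ if and
only if $\theta(F)=\theta(F')$ in $\pi_0T(X\setminus Y)$.
\end{theorem}

\begin{proof}
The condition is necessary by \eqref{theta}. For the converse write
$F=(f,t)$ and $F'=(f',h)$. Put $\Gamma=V(f)$ and
$K=\Gamma\setminus Y$. In $\Gamma$ the set $Y$ is defined by the single
equation $t$. So $F\approx F'$ on $\Gamma$ by \ref{4.1}. After applying
some $\psi_m$ and lifting the moves we may assume that $F'=F$ on
$\Gamma$.

Put $\varphi_i=f_i^{1/q}$, with $q$ so large that the entries of $f'$
lie in $(\varphi)^2$. Put $g=f'+h\varphi$. Then $(g,h)\sim F'$, and
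$g=M\varphi$ for a square matrix $M\equiv h\cdot1\bmod(\varphi)$. As
$h$ is a unit along $K$, we have $V(g)=\Gamma\cup\Gamma^*$ with
$\Gamma^*$ closed and $\Gamma\cap\Gamma^*\subseteq Y$. Choose $b\in R$
equal to $h$ on $\Gamma$ and to $0$ on $\Gamma^*$. With $e=q^{1-r}$
consider the arcs
\[
F_0(w)=(f,\,tw^e),\qquad F_1(w)=(g,\,h+(w-1)b).
\]
Their values at $w=1$ have the same class.

Choose a multiple $s$ of $t$, equal to a power $t^d$ on $\Gamma$, such
that $b$ and the leading principal minors of $M$ are units on $X_s$.
Over $R_s$ the matrix $M$ is a product of elementary and diagonal
matrices, and $h-b\in\Rad(g)$. So over $R_s[w]$ there is a unit
$\lambda$ with
\[
F_1\sim(g,bw)\sim(\varphi,\lambda w),\qquad
F_0\sim(\varphi,t^{1/e}w).
\]
The last relation follows from \ref{2.2}(c), which also shows that
$F_0\approx F_1$ over $R_s[w]$. By \ref{5.1} we get
$F_0(s^N)\approx F_1(s^N)$ for all large $N$.

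Take $N$ such that $n=1+dNe$ is an integer. Then
$F_0(s^N)\sim(f,t^n)$, while $F_1(s^N)$ has the form $(g,h')$. Thus
$(g,h')$ has the class $n\theta(F)$, which is also the class of
$(g,h^n)$. By \ref{5.2} it follows that
\[
\psi_nF\approx(g,h')\approx(g,h^n)\sim\psi_nF'.\qedhere
\]
\end{proof}

\subsection{Patching}
Let $R\to R'$ be the perfection of an \'etale homomorphism that is an
isomorphism modulo an element $a$. Then $R=R_a\times_{R'_a}R'$, and
$R'_a=R_a+a^NR'$ for all $N$.

\begin{lemma}\label{5.4}
Let $F\in R_a^r$ and $F'\in R'^{\,r}$ satisfy $F\sim F'$ over $R'_a$.
Then there is a tuple $F''\in R^r$ with $F''\sim F$ over $R_a$ and
$F''\sim F'$ over $R'$.
\end{lemma}

\begin{proof}
By \eqref{rad} we have $F'=\gamma_h(F)$, where $\gamma_h$ is a
composite of substitutions $y_i\mapsto y_i+h_\mu y_j^{1/q}$,
$i\neq j$, with coefficients $h=(h_\mu)$ in $R'_a$. For variables
$z=(z_\mu)$ the map $\gamma_{h-z}\circ\gamma_h^{-1}$ is given by
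elements of $R'_a[z,y]$, and it is the identity for $z=0$. So for large
$N$ the map $\gamma_{h-a^Nz}\circ\gamma_h^{-1}$ is defined over $R'[z]$
and is the identity modulo $\Rad(a)$.

Write $h=h'+a^Nh''$ with $h'$ over $R_a$ and $h''$ over $R'$. The
substitution $z=\sigma h''$ gives a homotopy over $R'$ from $F'$ to a
tuple that agrees with $\gamma_{h'}(F)$ over $R'_a$. These two tuples
glue to the required $F''$ (cf.\ \ref{3.2}).
\end{proof}

\subsection{The local-global principle}
From now on $X$ is a smooth affine variety over $k$, and $Y$ is a
closed subset of pure codimension $r$. Tuples still have entries in the
perfect closure. For a tuple $F$ with zero set $Y$ let $z(F)$ be
$q^{-r}$ times the cycle of $V(F_1^q,\ldots,F_r^q)$, for large $q$. Let
$C_Y$ be the $\Q$-vector space on the components of $Y$. There is the
exact localization sequence
\begin{equation}\label{loc}
\pi_0T(X)\to\pi_0T(X\setminus Y)\stackrel{\partial}{\longrightarrow}
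C_Y\to\CH^r(X)_{\Q}.
\end{equation}
We scale $\partial$ so that $\partial\theta=[0]$ on $\A^r$. Then
$\partial\theta(F)=z(F)$.

Suppose that $\eta\in\pi_0T(X\setminus Y)$ satisfies
$\partial\eta=z(F)$. By \eqref{loc}, \ref{4.3} and \eqref{theta} there
are $m\geq1$ and a matrix $g$ of determinant one such that
\begin{equation}\label{corr}
\theta(g\,\psi_mF)=m\eta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{1.4}]
Take $\eta=\theta(F')$ in \eqref{corr} and apply Theorem \ref{5.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.2}]
The necessity of (a) is clear. That of (b) holds because the cycle of a
complete intersection represents the top Chern class of a trivial
bundle.

Assume (a) and (b), and let $Y$ be the support of $Z$. By \eqref{loc}
there is a class $\eta$ with $\partial\eta=Z$. Call an affine \'etale
$X$-scheme $U$ \emph{good} if $Z$ pulls back to a $\Q$-complete
intersection on $U$. Taking $q$-th powers shows that tuples over the
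perfect closure suffice for this. An affine scheme \'etale over a good
one is good. By (a) the good schemes form a Nisnevich cover of $X$.

The Nisnevich topology on affine schemes is generated by the covers
$\{U_a,U'\}$ of $U$, where $U'\to U$ is affine, \'etale and an
isomorphism over $V(a)$ (cf.\ \cite[Prop.~2.3.2]{AHW1}). So it is
enough to show that $U$ is good whenever $U_a$ and $U'$ are good.

By \eqref{corr} we may choose the tuples $F$ on $U_a$ and $F'$ on $U'$
such that both have the class $m\eta$, for the same $m$. By Theorem
\ref{5.3} we have $F\approx F'$ on $U'_a$. After applying some $\psi_n$
the two tuples patch, by \ref{5.4}. Moves do not change the class, and
hence do not change the cycle. So the resulting tuple on $U$ has the
cycle $mnZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.1} and Corollary \ref{1.3}]
We may replace the ground field by its perfect closure. This does not
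change the underlying topological spaces, and equations descend after
taking $q$-th powers. Condition (b) of \ref{1.2} holds because
$\CH^r(\A^n)=0$.

For \ref{1.1} let $Z$ be the reduced cycle on $V(\mathfrak p)$. As
$V(\mathfrak p)$ is irreducible, any local set-theoretic equations
define a multiple of $Z$. For \ref{1.3}(a) let $Z$ be the cycle of the
ideal itself. In both cases condition (a) of \ref{1.2} holds.

For \ref{1.3}(b) let $p_1,\ldots,p_s$ generate $\mathfrak p$, and put
$r=\height\mathfrak p$. The hypothesis at $\mathfrak q$ says that for
some $N$ the equations
\[
f_i=\sum_j a_{ij}p_j\quad(1\leq i\leq r),\qquad
p_j^N=\sum_i b_{ji}f_i\quad(1\leq j\leq s)
\]
have a solution in $\widehat{A_{\mathfrak q}}$. By Artin approximation
\cite{Ar} they have a solution in the henselization of
$A_{\mathfrak q}$. There $V(\mathfrak p)$ remains irreducible, because
$A/\mathfrak p$ is normal. So condition (a) of \ref{1.2} holds again.
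The converse implications are obvious.
\end{proof}

\end{document}
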